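# Steeper unimodal maps have more entropy: a real proof of monotonicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider symmetric unimodal maps for which $xf''(x)/f'(x)$ is positive and non-increasing in $|x|$. We prove that in this class the kneading sequence and the topological entropy are monotone functions of the slopes, and are monotone in every family $f+c$. We also prove positive transversality whenever the critical orbit is periodic or summable. The class is infinite-dimensional. It contains $|x|^\ell+c$ for every real $\ell>1$, the sine family, and nowhere analytic maps. The proof uses only real variables.

## 1. Introduction

For piecewise affine maps, larger slopes force different dynamics. Misiurewicz and Visinescu [MV] proved that the entropy of a skew tent map increases with its slopes. Galeeva, Martens and Tresser [GMT] used return maps to nice neighbourhoods of the turning points to show that increasing the essential slopes of an eventually expanding piecewise affine map changes its topological type. For smooth maps with a critical point, the corresponding question is the *monotonicity problem*.

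### Previous results

Monotonicity of entropy for $x^2+c$ is due to Milnor–Thurston, Douady–Hubbard and Sullivan; see [MT, Do]. Tsujii [Ts] deduced it from a positive transversality inequality. These proofs also cover $x^{2d}+c$. Monotonicity is known for $a\sin\pi x$ [RvS], and isentropes of real polynomials with real critical points are connected [BvS]. Levin [Le] proved transversality for unicritical polynomials with summable critical orbit.

Levin, Shen and van Strien [LSvS] treated families having suitable holomorphic extensions. They also treated $|x|^\ell+c$ when $\ell$ is large in terms of the combinatorics. A recent preprint of Benedicks and Rodrigues [BR] announces monotonicity for the pure powers $a-|x|^\ell$, $\ell>1$, by Teichmüller theory. The preprints [Ta, LLW] also address the problem. We use none of these three preprints.

The established proofs all rely on complex analysis. As [LSvS] records, no purely real method had succeeded for any $\ell>1$, and the complex methods break down for non-analytic families. Some hypothesis on the shape of the map is needed, since unimodal families $af$ can fail to be monotone [Br].

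### Results

Let $0<L\le\infty$. Let $\mathcal K$ be the class of even $C^1$ functions $f$ on $(-L,L)$ that are $C^2$ with $f'>0$ on $(0,L)$, and for which
$$k(x)=\frac{xf''(x)}{2f'(x)}\qquad(0<x<L)$$
is piecewise $C^1$, **positive and non-increasing**.

Examples are $|x|^\ell+c$ for $\ell>1$, $\log\cosh x$, and $\sqrt{1+x^2}$. Another is $1-2a\cos(\pi x/2)$ on $(-1,1)$, which is conjugate to $a\sin\pi x$. Every $k$ as above can be integrated to a member of $\mathcal K$. So $\mathcal K$ contains nowhere analytic $C^\infty$ maps, and maps with flat critical points.

Write
$$c_n=f^n(0),\qquad D_n=(f^n)'(c_1),\qquad D_0=1 .$$
The *kneading sequence* is $\theta(f)=(\operatorname{sgn}D_n)_{n\ge1}$, ordered lexicographically. Our maps have a minimum at $0$, so $\theta(g)\le\theta(f)$ implies $h_{\rm top}(g)\ge h_{\rm top}(f)$ by [MT].

**Theorem 1 (monotonicity in the slopes).** *Let $f,g:[-1,1]\to[-1,1]$ be $C^1$ maps that belong to $\mathcal K$ on $(-1,1)$ and satisfy $f(\pm1)=g(\pm1)=1$. If $|f'|\le|g'|$ everywhere, then*
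$$\theta(g)\le\theta(f)\qquad\text{and}\qquad h_{\rm top}(g)\ge h_{\rm top}(f).$$
*If $f\ne g$ and one of the two maps has a periodic critical point, then $\theta(g)<\theta(f)$.*

**Theorem 2 (translation families).** *Let $f\in\mathcal K$ be defined on $\mathbb R$. Then $\theta(f+c)$ is non-decreasing in $c$, and the entropy of $f+c$, as a map of $[-\infty,\infty]$, is non-increasing in $c$. The kneading sequence of a periodic critical point occurs for at most one $c$.*

Both follow from a positivity statement about a single map.

**Theorem 3 (positive transversality at every scale).** *Let $f\in\mathcal K$ have its critical orbit in a compact subset of $(-L,L)$. Let $P$ be the period of $0$, with $P=\infty$ if $0$ is not periodic. Assume $\sum_{n<P}|D_n|^{-1}<\infty$. Then for every $s\ge0$,*
$$A(s):=\sum_{0\le n<P,\ |c_n|\le s}\frac1{D_n}>0 .$$
*In particular $\sum_{n<P}1/D_n>0$.*

For $P<\infty$ the last inequality is Tsujii's. For $P=\infty$ it gives the non-degeneracy condition used in parameter exclusion theorems such as [GS].

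For pure powers, Theorem 2 gives an independent proof of the result announced in [BR]. To our knowledge the following are new:

- monotonicity for a general class of smooth maps having no holomorphic extension;
- the comparison of two maps of different shapes in Theorem 1;
- transversality at all summable parameters for non-integer exponents and for non-analytic maps;
- positivity of all the truncated sums $A(s)$.

Positivity of $k$ cannot be dropped. For $f=-Be^{-x^2}$ the function $k=\frac12-x^2$ is decreasing. When $B$ is large, $f+c$ has entropy $\log2$ at $c=B/2$, and entropy $0$ for $c<0$ and for $c>B$. We do not treat asymmetric maps, or arbitrary symmetric maps with negative Schwarzian derivative.

### Method

For each $s$ we take an explicit vector field on $[-s,s]$ and subtract its pullback by the first return map. This gives a function $\psi$ whose sum along the critical orbit, with weights $1/D_n$, telescopes to zero. We show that $\psi$ is increasing. Summation by parts then expresses $A(s)$ as a positive combination of the values $A(s')$ with $s'<s$.

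Monotonicity of $\psi$ rests on an explicit bound for the nonlinearity of first return maps (Proposition 5). We use Singer's argument [Si], first closer returns as in Guckenheimer [Gu], and nice points as in Martens [Ma] and [GMT].

## 2. Preliminaries

Sections 2–5 prove Theorem 3. We may make $k$ constant beyond a compact set containing the critical orbit. Thus we assume that $f\in\mathcal K$ is defined on $\mathbb R$ and equals $a|x|^\ell+\text{const}$ for large $|x|$, with $a>0$ and $\ell>1$.

For $x\ge0$ write
$$x_i=|f^i(x)| .$$
A point $x>0$ is *nice* if $x_i\ge x$ for all $i$.

For a local diffeomorphism $g$ put $\omega_g=g''/(2g')$. Then
$$\omega_{g\circ h}=\omega_h+h'\cdot\omega_g\circ h, \tag{1}$$
and the Schwarzian derivative of $g$ is $2(\omega_g'-\omega_g^2)$. For $x>0$ we have $\omega_f=k/x$, so
$$\omega_f'-\omega_f^2=(xk'-k-k^2)/x^2<0 .$$
The composition rule for the Schwarzian has two standard consequences.

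- The function $|(f^n)'|^{-1/2}$ is strictly convex on intervals without critical points of $f^n$.
- If $g$ is a composition of inverse branches of $f$, reflections and Möbius maps, then $\omega_g$ is continuous, piecewise $C^1$, and satisfies $\omega_g'\ge\omega_g^2$.

**Lemma 1.** *Let $\omega$ be continuous and piecewise $C^1$ on an interval, with $\omega'\ge\omega^2$. Let $\eta(y)=1/(b-y)$, with $b$ outside the interval. If $\omega\le\eta$ at a point, then $\omega\le\eta$ to its left. If $\omega\ge\eta$ at a point, then $\omega\ge\eta$ to its right.*

*Proof.* Since $\eta'=\eta^2$, the function $(\omega-\eta)\exp(-\int(\omega+\eta))$ is non-decreasing. ∎

**Lemma 2.** *Every periodic point of period $N<P$ has a multiplier of modulus greater than $1$.*

*Proof.* Suppose $\xi$ is a counterexample, and put $T=f^{2N}$. The cycle of $\xi$ does not contain $0$, so $0<T'(\xi)\le1$. By strict convexity of $(T')^{-1/2}$, we have $T'<1$ on one side of $\xi$, up to the next critical point $\zeta$ of $T$. This point exists because $|T'|\to\infty$ at infinity.

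Thus $T$ maps the closed interval between $\xi$ and $\zeta$ into itself, with $0\le T'\le1$, and all its points converge to $\xi$. Some iterate of $\zeta$ is $0$. If $P<\infty$, the cycles of $0$ and $\xi$ must coincide. If $P=\infty$, then $|D_n|$ is bounded along a subsequence. Both are contradictions. ∎

A *gap of period $N$* is an interval $(p,q)$, with $0<p<q$, such that:

- **(G1)** $p$ and $q$ are nice, and $x_N<x$ for $x\in(p,q)$;
- **(G2)** $x_i>q$ for $x\in[p,q)$ and $0<i<N$;
- **(G3)** for one choice of sign, $F=\pm f^N$ maps $[p,q]$ onto $[-p,q]$ with $F'\ge1$.

A gap contains no nice point. We say that $x$ has its *first closer return at time $N$* if $x_N<x\le x_i$ for $0<i<N$.

**Lemma 3.** *If $x$ has its first closer return at a time $N<P$, then $x$ lies in a gap of period $N$.*

*Proof.* If $t_i=t$ for some $0<i<N$ and $t_j\ge t$ for all $j<i$, then $t$ is nice. Hence $x$ belongs to the bounded open set
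$$\{t>0:\ t_N<t<t_i\ \text{ for }0<i<N\}.$$
Let $(p,q)$ be its component. Since $f^N(0)\ne0$, we have $p>0$. By the first sentence, each endpoint $t$ satisfies $t_N=t$ and is nice.

There is no critical point of $f^N$ in $[p,q]$. Choose the sign so that $F=\pm f^N$ is increasing there. Then $F(q)=q$ and $F(p)=\pm p$. For each endpoint $t$, one of $\pm t$ is fixed by $f^N$, so $F'(t)>1$ by Lemma 2. Since $F(t)<t$ on $(p,q)$, this excludes $F(p)=p$. Convexity of $(F')^{-1/2}$ now gives (G3).

Let $t\in[p,q)$ and $0<i<N$. We have $t_i\ne q$, since $q$ is nice and $t_N<q$. If $t\in(p,q)$ and $t_i<q$, then $t_i\in(p,q)$ has a closer return at time $N-i<N$, which is impossible. This proves (G2) on $(p,q)$, and continuity gives it at $p$. ∎

In Section 4 we will apply the estimates of Section 3 to a modification of $f$. For this reason Section 3 uses only $f\in\mathcal K$ and the following property, in which $P$ is just a fixed bound.

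> $(H_s)$ Every $x>s$ that has its first closer return at a time $N<P$ lies in a gap of period $N$.

## 3. The nonlinearity of first return maps

### Passing through a gap

Fix a gap $(p,q)$ of period $N$. Let $I$ be the component of
$$\{x\ge0:\ x_N<q<x_i\ \text{ for }0<i<N\}$$
that contains $[p,q)$. The map $F$ is increasing on $I$. Since $q$ is nice,
$$\text{either } I=[0,q),\qquad\text{or } I=(e,q)\text{ with }F(e)=-q. \tag{2}$$
Let $G$ be the inverse of $F$ on $\overline I$, and put $E=f\circ G$. Then $E$ is an inverse branch of $\pm f^{N-1}$. Where $G>0$, formula (1) gives
$$\omega_G=\omega_E-G'\,k(G)/G. \tag{3}$$

If $r_1,\dots,r_{n-1}\neq0$, let $\Gamma_{r,n}$ be the local inverse of $f^{n-1}$ that sends $f^n(r)$ to $f(r)$.

Suppose that $n_0$ is the first time $i\ge1$ with $r_i<q$. Suppose also that $n=n_0+dN$ with $d\ge1$, and that
$$\xi_i:=r_{n_0+iN}\in(p,q)\qquad(0\le i<d).$$
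We call this a *passage* through the gap. Put $\xi_d=F(\xi_{d-1})=\pm f^n(r)$. Since $F>-p$ on $(p,q)$, we have $\xi_{i+1}=F(\xi_i)<\xi_i$ for every $i<d$.

Let $\Gamma_0(y)=\Gamma_{r,n_0}(\pm y)$, with the sign chosen so that $\Gamma_0(\xi_0)=f(r)$. Put $\Gamma_{i+1}=\Gamma_i\circ G$. Then $\Gamma_d$ equals $\Gamma_{r,n}$ up to a reflection of the variable, and
$$\omega_{\Gamma_{i+1}}(\xi_{i+1})=\omega_G(\xi_{i+1})+G'(\xi_{i+1})\,\omega_{\Gamma_i}(\xi_i). \tag{4}$$

**Lemma 4.** *Suppose $\omega_E(q)\le k(q)/q$ and $q<b\le q+q/k(q)$. If $\omega_{\Gamma_i}(\xi_i)\le1/(b-\xi_i)$ holds for $i=0$, then it holds for all $i\le d$.*

*Proof.* Let $T(x)=1/(b-x)$, so that $\omega_T(x)=1/(b-x)$. Since $0<G'(q)\le1$, formulas (1) and (3) give
$$\omega_{T\circ G}(q)\le(1-G'(q))\frac{k(q)}q+\frac{G'(q)}{b-q}\le\frac1{b-q}.$$
By Lemma 1, $\omega_{T\circ G}(y)\le1/(b-y)$ on $[-p,q]$. If the bound holds for $i$, then (4) gives $\omega_{\Gamma_{i+1}}(\xi_{i+1})\le\omega_{T\circ G}(\xi_{i+1})$. ∎

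### The main estimate

For $0\le R\le s$ and $s>0$ define
$$b(R,s)=s+\frac{s}{k+k(k+1)(1-R/s)},\qquad k=k(s).$$
This is increasing in $R$, and $s<b(R,s)\le b(s,s)=s+s/k(s)$.

It is also non-decreasing in $s$. Indeed, it is decreasing in $k$, and for fixed $k$ it equals
$$s+\frac{s^2}{k\,((k+2)s-(k+1)R)}.$$
For $R>0$ this is convex on $s\ge R$, with derivative zero at $s=R$. For $R=0$ it is linear and increasing.

Say that $(r,n)$ is *$b$-bounded* if, with $y=f^n(r)$, we have $|y|<b$ and
$$-\frac1{b+y}\le\omega_{\Gamma_{r,n}}(y)\le\frac1{b-y}.$$
This condition is invariant under reflection of the variable, and it becomes weaker as $b$ decreases to $|y|$.

An interval $J\subset[0,s)$, possibly a single point, is a *return interval of time $n$ for $s$* if $x_n<s<x_i$ for all $x\in J$ and $0<i<n$.

**Proposition 5.** *Let $s$ be nice and assume $(H_s)$. Let $J$ be a return interval for $s$ of finite time $n\le P$. Then $(r,n)$ is $b(R,s)$-bounded for all $r,R\in J$.*

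*Proof.* We use induction on $n$, for all $s$ simultaneously. For $n=1$ the map $\Gamma_{r,1}$ is the identity. Let $n>1$.

**Step 1: reduction to a passage.** The smallest of $R_1,\dots,R_{n-1}$ has its first closer return at some time $N<n$. So it lies in a gap $(p,q)$ of period $N$. As $s$ is nice, $s\le p$.

For $x\in J$ and $0<i<n$, the point $x_i$ differs from the nice points $p$ and $q$, because $x_n<p$. By connectedness, $x_i$ lies in the same one of the intervals $(p,q)$, $(q,\infty)$ as $R_i$. Hence all points of $J$ make a passage through the gap, with the same $n_0$ and $d$.

Both $J$ and $I$ are return intervals for $q$, of times $n_0<n$ and $N<n$. By induction, $(r,n_0)$ is $b(R,q)$-bounded. Applying the induction hypothesis to $I$, and letting its second point tend to $q$, gives
$$-\frac1{B+y}\le\omega_E(y)\le\frac1{B-y}\quad\text{on }F(\overline I),\qquad B=q+\frac q{k(q)}. \tag{5}$$
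Lemma 4 now gives the required upper bound, even with $b(R,q)$ in place of $b(R,s)$. It remains to prove the lower bound, and it suffices to do so with $b(R,p)$.

**Step 2: a recursion for the lower bound.** Rescale so that $p=1$, and write
$$k=k(p),\qquad \ell=1+2k,\qquad \tau=G'(-1)\in(0,1],\qquad m_0=-\omega_G(-1).$$
Say that $w>0$ is *valid at step $i$* if
$$\omega_{\Gamma_i}(\xi_i)\ge-\frac1{1+1/w+\xi_i}.$$
Any number larger than a valid one is valid. Put
$$W=k+k(k+1)(1-R),$$
so that $1+1/W=b(R,p)\le b(R,q)$. Then $W$ is valid at step $0$. We must show that it is valid at step $d$.

For $T(x)=1/(1+1/w+x)$ we have $\omega_{T\circ G}(-1)=-m_0-\tau w/(1+2w)$. By (4) and Lemma 1,
$$w\text{ valid at step }i\ \Longrightarrow\ \text{every positive }w'\ge m_0+\frac{\tau w}{1+2w}\text{ is valid at step }i+1. \tag{6}$$
If $m_0\le0$, then $W$ stays valid and we are done. So assume $m_0>0$.

For any $m\ge m_0$, Lemma 1 gives $\omega_G(y)\ge-m/(1+m(1+y))$ on $[-1,q]$. Integrating twice,
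$$G(y)\ge1+\frac{\tau(1+y)}{1+m(1+y)}\qquad(-1\le y\le q). \tag{7}$$

**Step 3: the size of the gap.** Put
$$\rho_1=\frac{q-1}{q+1},\qquad m(t)=\frac{k(1-t)}{1+\ell t}+k\tau .$$
Since $k(q)\le k$, inequality (5) gives
$$\omega_E(-1)\ge-\frac1{q+q/k-1}=-\frac{k(1-\rho_1)}{1+\ell\rho_1}\ge-k. \tag{8}$$
By (3), $m_0\le m(\rho_1)$. Then (7) at $y=q$ shows that $t=\rho_1$ satisfies
$$\tau\le t+\frac{2t\,m(t)}{1-t},\qquad\text{equivalently}\qquad \tau(1-\ell^2t^2)\le\ell t(1-t^2). \tag{9}$$
The function $\ell t(1-t^2)/(1-\ell^2t^2)$ increases from $0$ to $\infty$ on $[0,1/\ell)$. Define $\rho\in(0,1/\ell)$ by
$$\tau=\frac{\ell\rho(1-\rho^2)}{1-\ell^2\rho^2},$$
and put $m=m(\rho)$. Then $\rho\le\tau$. By (9), $\rho\le\rho_1$, so $m\ge m_0$. Equality holds in (9) at $t=\rho$, and therefore (7) yields
$$G(y)\ge1+\rho(1+y)\qquad\text{for }-1\le y\le\frac{1+\rho}{1-\rho}. \tag{10}$$
Here $1+2\rho+2\rho^2<(1+\rho)/(1-\rho)\le q$.

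Let $\Phi(w)=m+\tau w/(1+2w)$ and $w_*=m/(1-\rho)$. Substituting the value of $\tau$ gives $w_*=k(1+\ell\rho^2)/(1-\ell^2\rho^2)$, and then
$$1+2w_*=\frac\tau\rho,\qquad w_*=k+k(k+1)\frac{2\tau\rho}{1-\rho^2},\qquad \Phi(k)=k+k(k+1)\frac{2\tau\rho\,(1-\rho/\ell)}{1-\rho^2}.$$
The first identity shows that
$$\Phi(w)\le(1-\rho)w_*+\rho w\le w\qquad\text{for }w\ge w_*. \tag{11}$$
The third, together with $\rho<1/\ell$, shows that
$$\Phi(k)\le k+2k(k+1)\tau\rho. \tag{12}$$

**Step 4: the position of $R$.** Put $X=-F(R)$ if $R\in I$, and $X=q$ otherwise. By (2), $R\le G(-X)$ in both cases. The function $\omega_G$ is non-decreasing and negative at $-1$, so $G$ is concave on $[-X,-1]$. Hence
$$1-R\ge\tau(X-1). \tag{13}$$

*Case (a): $X\ge1+2\rho+2\rho^2$.* By (13),
$$1\ge1-R\ge2\tau\rho(1+\rho)\ge2\rho^2(1+\rho).$$
So $\rho<3/5$, which implies $(1+\rho)(1-\rho^2)\ge1$. Thus $1-R\ge2\tau\rho/(1-\rho^2)$, that is, $W\ge w_*$. By (6) and (11), $W$ is valid at every step.

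*Case (b): $X<1+2\rho+2\rho^2$.* Then $X<q$, so $R\in I$. It follows that $n_0=N$ and $J\subset I$.

The passage of $R$ consists of $d$ decreasing points of $(1,q)$, starting at $X$. By (10), $G(1)\ge1+2\rho$ and $G(G(1))\ge1+2\rho+2\rho^2$. Hence $d\le2$, and $X\ge1+2\rho$ if $d=2$.

Since $r\in I$, we have $\Gamma_1(y)=E(-G(y))$. This formula defines $\Gamma_1$ on all of $[-1,\xi_1]$. By (1), (3) and (8),
$$\omega_{\Gamma_1}(-1)=(1-\tau)\,\omega_E(-1)-k\tau\ge-k .$$
By Lemma 1, $k$ is valid at step $1$. If $d=1$ we are done, because $k\le W$. If $d=2$, then $\Phi(k)$ is valid at step $2$. In that case (13) gives $1-R\ge2\tau\rho$, so $\Phi(k)\le W$ by (12). ∎

## 4. A differential inequality at every radius

We return to the map of Theorem 3. By Lemma 3 it satisfies $(H_s)$ for all $s$. In particular (5) holds for every gap of period less than $P$.

Fix any $s>0$, not necessarily nice. From now on put
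$$k=k(s),\qquad \beta=\frac{k}{(k+1)s},\qquad v(x)=x(1-\beta|x|),\qquad u=f'v\quad\text{on }[-s,s].$$
The function $u$ is even and $u(0)=0$. For $0<x\le s$ we have $k(x)\ge k$, so
$$\frac{u'(x)}{f'(x)}=1-2\beta x+2k(x)(1-\beta x)\ge1+2k\Big(1-\frac xs\Big). \tag{14}$$
Where it makes sense, define
$$\chi_n(x)=u(x)-\frac{v(f^n(x))}{(f^{n-1})'(f(x))}.$$

**Proposition 6.** *Let $0<r<s$ and let $n\le P$ be finite. If $r_n<s<r_i$ for $0<i<n$, then $\chi_n'(r)>0$.*

*Proof.* Put $y=r_n$ and $\omega=\operatorname{sgn}(f^n(r))\,\omega_{\Gamma_{r,n}}(f^n(r))$. The subtracted term in $\chi_n$ is $(v\,\Gamma_{r,n}')\circ f^n$. Its derivative at $r$ is
$$f'(r)\,[\,1-2\beta y+2y(1-\beta y)\omega\,].$$
By (14), it suffices to prove
$$y\,[(1-\beta y)\omega-\beta]<k(1-r/s). \tag{15}$$
This is clear if $y=0$ or $n=1$, so assume $y>0$ and $n>1$.

If $\omega\le1/(b-y)$ for some $b>y$, the left side of (15) is at most $y(1-\beta b)/(b-y)$. For $b=b(r,s)$ we have $1-\beta b>0$ and
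$$\frac{y(1-\beta b)}{b-y}<\frac{s(1-\beta b)}{b-s}=k(1-r/s). \tag{16}$$
So (15) holds whenever $\omega\le1/(b(r,s)-y)$.

The smallest of $r_1,\dots,r_{n-1}$ lies in a gap $(p,q)$ of period $N<n$, and $s<q$. If $s\le p$, then $\{r\}$ is a return interval for $p$. Proposition 5 finishes the proof, since $b(r,p)\ge b(r,s)$.

Assume $p<s$. Then $r<p$, since otherwise the gap properties would give $n=N$. The orbit of $r$ makes a passage through the gap, with $\xi_0,\dots,\xi_{d-1}>s$ and $\xi_d=\pm y$. If $\xi_d=y$, then Proposition 5 for $q$ and Lemma 4 give $\omega\le1/(b(r,q)-y)$, which suffices.

It remains to treat the case $\xi_d=-y$. We first make $k(\cdot)$ constant on $(0,s]$.

**A modified map.** Let $\tilde f\in\mathcal K$ agree with $f$ for $|x|\ge s$ and have $\tilde k\equiv k(s)$ on $(0,s]$. On $[0,s]$ we have $\tilde f'\ge f'$, hence $\tilde f\le f$.

We have $[-s,q)\subset F(I)$. This follows from (2): if $I=[0,q)$, then $F(r)=-\xi_0<-s$. So we may define
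$$\tilde G=(\tilde f|_{[0,\infty)})^{-1}\circ E\ \ge\ G\qquad\text{on }[-s,q].$$
Now $\tilde G(-p)\ge p$. Also $\tilde G(-s)<s$, because $F(s)>-s$. Hence $\tilde G(-\tilde p)=\tilde p$ for some $\tilde p\in[p,s)$.

We claim that $(\tilde p,q)$ is a gap of $\tilde f$ of period $N$. For $x\in[\tilde p,q)$ we have $\tilde f(x)\in f(I)$. This gives (G2), and shows that $\tilde F=\tilde G^{-1}$ equals $\pm\tilde f^N$. Both endpoints are nice for $\tilde f$.

By (5), $-\omega_E(-t)\le k(q)/q\le k/t$ for $p\le t\le s$. Therefore
$$E'(-\tilde p)\le(\tilde p/p)^{2k}E'(-p),\qquad\text{while}\qquad \tilde f'(\tilde p)\ge(\tilde p/p)^{2k}f'(p).$$
Thus $\tilde F'(\tilde p)\ge F'(p)\ge1$. Also $\tilde F'(q)=F'(q)\ge1$. Strict convexity gives $\tilde F'>1$ on $(\tilde p,q)$, and the claim follows.

The map $\tilde f$ satisfies $(H_{\tilde p})$. Indeed, the claim covers the points of $(\tilde p,q)$, and $q$ is nice. First closer returns and gaps to the right of $q$ are the same as for $f$.

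Choose $\tilde r\in[r,s)$ with $\tilde f(\tilde r)=f(r)$. At times $1,\dots,n$ its $\tilde f$-orbit is the $f$-orbit of $r$, and the inverse branch $\Gamma$ is the same. As before, $n\ne N$ forces $\tilde r<\tilde p$. Since $\tilde F(\xi_{d-1})=-y$ and $\tilde F'\ge1$,
$$0<s-\tilde p<\xi_{d-1}-\tilde p\le\tilde p-y .$$

**Conclusion.** Rescale so that $\tilde p=1$. The last display gives $y<1$ and $1<s<2-y\le1/y$. Apply Proposition 5 to $\tilde f$ and the return interval $\{\tilde r\}$ for $\tilde p$. Since $\tilde r\ge r$, we obtain
$$\omega\le\frac1{b-y},\qquad b=1+\frac1{k+k(k+1)(1-r)} .$$
Put $\kappa=(k+1)/k$ and
$$\Delta(\sigma)=k(1-r\sigma)-\frac{y(\kappa-\sigma b)}{\kappa(b-y)}.$$
Inequality (15) follows if $\Delta(1/s)>0$. Now $\Delta$ is affine and $y<1/s<1$. The computation (16) with radius $1$ gives $\Delta(1)>0$. So it suffices to show $\Delta(y)\ge0$.

Using $k(1-r)=(\kappa-b)/(\kappa(b-1))$, we find
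$$\Delta(y)=(1-y)\left[k-\frac{y\,(b^2-\kappa)}{\kappa(b-y)(b-1)}\right].$$
The bracket is non-negative, because $0<y/(b-y)\le1/(b-1)$ and
$$k\kappa(b-1)^2-(b^2-\kappa)=k(b-\kappa)^2\ge0 .\qquad∎$$

## 5. Proof of Theorem 3

Keep $s$, $v$ and $u$ as in Section 4.

**Lemma 7.** *If $1\le j<P$ and $s_j\le s\le s_i$ for $0<i<j$, then*
$$\frac{v(f^j(s))}{(f^j)'(s)}<v(s).$$

*Proof.* If $s_j=s$, then $|(f^j)'(s)|>1$ by Lemma 2, and the claim follows.

Otherwise $s$ lies in a gap $(p,q)$ of period $j$, and the left side equals $v(F(s))/F'(s)$. The claim is clear if $F(s)\le0$. If $F(s)>0$, let $z\in(p,s)$ be the zero of $F$. Proposition 6 applies with $n=j$ at every point of $[z,s)$. Hence $\chi_j(s)>\chi_j(z)=u(z)>0$. Dividing by $f'(s)$ gives the claim. ∎

For $x\in[0,s]$, let $n(x)$ be the least $n\ge1$ with $x_n\le s$, or $\infty$ if there is none. Define
$$\psi(x)=\begin{cases}\chi_{n(x)}(x)&\text{if }n(x)\text{ is finite and }n(x)\le P,\\ u(x)&\text{otherwise.}\end{cases}$$

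**Lemma 8.** *The function $\psi$ is strictly increasing on $[0,s]$.*

*Proof.* For finite $M\le P$, let $\psi_M(x)=\chi_{n(x)}(x)$ if $n(x)\le M$, and $\psi_M(x)=u(x)$ otherwise. Only finitely many $x$ satisfy $x_i=s$ for some $1\le i\le M$. Between these points $\psi_M'>0$, by Proposition 6 and (14).

A discontinuity can occur only at a point $x$ with $n=n(x)\le M$ and $x_n=s$. Near such an $x$, the function $t\mapsto t_n$ is strictly monotone on $t\ge0$. Let $\varepsilon=1$ if it is increasing and $\varepsilon=-1$ if it is decreasing. For $t$ near $x$,
$$\psi_M(t)=u(t)-\frac{\varepsilon\,V(t_n)}{|(f^{n-1})'(f(t))|}.$$
Here $V(z)=v(z)$ for $z\le s$. For $z>s$ we set $V(z)=v(f^j(z))/(f^j)'(z)$ if $z$ first enters $[-s,s]$ at a time $j\le M-n$, and $V(z)=0$ otherwise.

A single one of these formulas applies to all $z$ slightly larger than $s$. By Lemma 7, $V(s+)<V(s)$. So the jump of $\psi_M$ at $x$ is upward, for either sign of $\varepsilon$. Thus $\psi_M$ is strictly increasing. If $P<\infty$, take $M=P$.

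If $P=\infty$, then $\psi=\lim_M\psi_M$ pointwise, so $\psi$ is non-decreasing. Let $U\subset(0,s)$ be an open interval. If no point of $U$ returns, then $\psi=u$ on $U$. Otherwise let $n$ be the least return time on $U$. Then $x_n<s$ and $\psi=\chi_n$ on some subinterval of $U$. In neither case is $\psi$ constant on $U$. ∎

*Proof of Theorem 3.* Consider the finite signed measure
$$\nu=\sum_{n<P}D_n^{-1}\delta_{|c_n|}.$$
The function $A(s)=\nu([0,s])$ is right-continuous, and $A(0)=1$. Suppose the theorem fails, and let $s$ be the least number with $A(s)\le0$. Then $s>0$. Construct $\psi$ for this $s$.

First, $\psi(s)>0$. If $P<\infty$, then $s=|c_i|$ for some $0<i<P$, so $n(s)<P$ and Lemma 7 applies. If $P=\infty$, then either Lemma 7 applies or $\psi(s)=u(s)>0$.

Next,
$$\int_{[0,s]}\psi\,d\nu=0. \tag{17}$$
To see this, let $n<n'\le P$ be consecutive times at which the critical orbit visits $[-s,s]$. By the chain rule,
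$$\frac{\psi(|c_n|)}{D_n}=\frac{u(c_n)}{D_n}-\frac{v(c_{n'})}{D_{n'-1}}.$$
The last fraction equals $u(c_{n'})/D_{n'}$ if $n'<P$, and it vanishes if $n'=P$. If there is no visit after time $n$, it is absent. So the sum telescopes. Its initial term is $u(0)=0$. If there are infinitely many visits, the remainder tends to zero because $1/D_n\to0$. This proves (17).

By (17) and Fubini's theorem,
$$\psi(s)A(s)=\int_{[0,s]}(\psi(s)-\psi)\,d\nu=\int_{\psi(0)}^{\psi(s)}\nu\{x\in[0,s]:\psi(x)<\lambda\}\,d\lambda .$$
By Lemma 8, each set on the right has the form $[0,x]$ with $x<s$, or $[0,x)$ with $x\le s$. By the minimality of $s$, its measure is non-negative.

Choose $\delta\in(0,s)$ with $A\ge1/2$ on $[0,\delta]$. The integrand is then at least $1/2$ on the non-empty interval $(\psi(0),\psi(\delta))$. Hence $\psi(s)A(s)>0$, so $A(s)>0$. This is a contradiction. ∎

## 6. Proofs of Theorems 1 and 2

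The passage from positive transversality to monotonicity follows [Ts].

**Lemma 9.** *Let $(f_t)$ be a path of maps in $\mathcal K$, continuous in the local $C^1$ topology. Assume that they are all self-maps of $\mathbb R$, or all self-maps of $[-1,1]$ with $f_t(\pm1)=1$. Suppose that for $t<t'$ the function $f_t-f_{t'}$ is non-negative, non-increasing in $|x|$, and positive at $0$. Then $\theta(f_t)\ge\theta(f_{t'})$ for $t<t'$. The inequality is strict if either map has a periodic critical point.*

*Proof.* Suppose $0$ has period $P<\infty$ for $f=f_{t_0}$. For $t$ near $t_0$ put $\varphi=f_t-f$ and $\epsilon=|\varphi(0)|=\sup|\varphi|$. The differences $e_n=f_t^n(0)-c_n$ satisfy $e_0=0$ and
$$e_{n+1}=(f'(c_n)+o(1))\,e_n+\varphi(c_n)\qquad(t\to t_0).$$
Therefore
$$\frac{f_t^P(0)}{D_{P-1}}=\sum_{n<P}\frac{\varphi(c_n)}{D_n}+o(\epsilon).$$

For $0<\lambda<\epsilon$, the set $\{|\varphi|\ge\lambda\}$ is a closed symmetric interval about $0$. By Theorem 3,
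$$\sum_{n<P}\frac{|\varphi(c_n)|}{D_n}=\int_0^\epsilon\nu\{|\varphi|\ge\lambda\}\,d\lambda\ge\epsilon\min_sA(s).$$
The minimum is positive, since $A$ takes finitely many values.

So for $t\neq t_0$ near $t_0$, the number $f_t^P(0)/D_{P-1}$ has the sign of $t_0-t$. The first $P-1$ entries of $\theta(f_t)$ are constant near $t_0$. The $P$-th entry is $+1$, $0$, $-1$ for $t<t_0$, $t=t_0$, $t>t_0$ respectively.

Now fix $n$, and let $\theta^{(n)}(t)$ consist of the first $n$ entries of $\theta(f_t)$. It is locally constant at $t_0$ unless $0$ has period at most $n$ for $f_{t_0}$. In all cases, every $t_0$ has a neighbourhood in which
$$\theta^{(n)}(t)\ge\theta^{(n)}(t_0)\ge\theta^{(n)}(t')\qquad\text{for }t<t_0<t'.$$
By connectedness, $\theta^{(n)}$ is non-increasing. Since $n$ is arbitrary, so is $\theta(f_t)$. The local inequalities are strict at parameters where $0$ is periodic, which gives the last assertion. ∎

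*Proof of Theorem 2.* Apply Lemma 9 to $f_t=f-t$. ∎

*Proof of Theorem 1.* We may assume $f\ne g$. For $0\le t\le1$ define
$$f_t(x)=1-\int_{|x|}^1f'(z)^{1-t}\,g'(z)^t\,dz .$$
Then $f_0=f$, $f_1=g$ and $g\le f_t\le f$. So $(f_t)$ is a path of self-maps of $[-1,1]$. It is continuous in $C^1$, since $|f'|\le|f_t'|\le|g'|$ and $g'(0)=0$.

The function $k$ of $f_t$ is $(1-t)k_f+tk_g$, so $f_t\in\mathcal K$. For $t<t'$, the difference
$$f_t(x)-f_{t'}(x)=\int_{|x|}^1\big(f_{t'}'(z)-f_t'(z)\big)\,dz$$
is non-negative, non-increasing in $|x|$, and positive at $0$. Lemma 9 applies. ∎
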